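\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\renewcommand{\P}{\mathbb P}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}\newcommand{\cI}{\mathcal I}\newcommand{\cN}{\mathcal N}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\diam}{diam}\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}\DeclareMathOperator{\len}{len}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{claim}[thm]{Claim}
\newtheorem{ourthm}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\title[Confluence of geodesics in every dimension]{Confluence of geodesics for exponential metrics of log-correlated Gaussian fields in every dimension}
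\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Exponentiating a log-correlated Gaussian field on $\R^d$ produces a random fractal metric. For $d=2$ this is the Liouville quantum gravity metric, whose geodesics are known to merge. For $d\ge3$, such metrics were constructed by Ding, Gwynne, and Zhuang, and the behavior of their geodesics was left open. We prove that geodesics merge in every dimension, throughout the subcritical phase. First, any two geodesics within distance $\eps$ of each other coincide outside the $\eps^\beta$-neighborhoods of their endpoints, where $\beta>0$ is deterministic. Second, all geodesics from a fixed point to the complement of a neighborhood of that point share an initial segment. It follows that the geodesic frame has dimension one, and that the number of geodesics between two points is bounded by a constant. The proof follows the strategy by which Bates, Ganguly, and Hammond showed that geodesics in the directed landscape cannot be arbitrarily close without meeting. Their exactly solvable input is replaced by a contraction estimate that does not use planarity.
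\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Random metrics and confluence of geodesics}
In a Riemannian manifold, geodesics cannot merge. In the canonical fractal metrics on the plane they merge all the time, so that long journeys are carried by a sparse system of highways. This phenomenon, called \emph{confluence}, occurs in the Brownian map, in Liouville quantum gravity (LQG), and in the directed landscape. The known proofs rely on planarity, which lets one geodesic act as a barrier for another.

The LQG metric has an analogue on $\R^d$ for every $d\ge3$. Formally, it assigns to a path the length $\int e^{\xi h}|dx|$, where $h$ is a log-correlated Gaussian field. Ding, Gwynne, and Zhuang \cite{DGZ} constructed these \emph{exponential metrics} as subsequential limits, leaving open the behavior of their geodesics. A path in $\R^3$ is a barrier for nothing, and two geodesics could conceivably wind around one another at ever smaller distances without touching. We show that they do not.

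\begin{ourthm}\label{thm1}
In every dimension, two geodesics of an exponential metric that are sufficiently close must coincide away from their endpoints.
\end{ourthm}

This holds for all geodesics simultaneously. Near a typical point, no closeness assumption is needed.

\begin{ourthm}\label{thm2}
In every dimension, any two geodesics leaving a fixed point almost surely share an initial segment.
\end{ourthm}

The precise versions are Theorems~\ref{strong} and~\ref{point}. To state them we need to define the model.

\subsection{The model: exponential metrics}
Fix $d\ge2$, and write $B_r(z)$ for the open Euclidean ball and $B_r=B_r(0)$. A \emph{dyadic} number is an element of $\{1,\frac12,\frac14,\dots\}$.

\subsubsection{The field}
Let $W$ be a white noise on $\R^d\times(0,\infty)$. Let $\mathfrak k\ge0$ be a smooth radial function supported in $B_1$, with $\int\mathfrak k^2=1$. Put
\[
h_{a,b}(x)=\int_a^b\int_{\R^d}\mathfrak k\Big(\frac{x-y}{t}\Big)t^{-(d+1)/2}\,W(dy,dt).
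\]
For $a>0$ this is a smooth field of variance $\log(b/a)$. The random distribution $h_{0,b}$ has range of dependence $2b$, and $h_{0,b}(b\,\cdot)$ has the law of $h_{0,1}$. We consider
\[
h=h_{0,1}+\psi,
\]
where $\psi$ is any continuous function independent of $h_{0,1}$. Taking for $\psi$ the contribution of the scales $t>1$, normalized to vanish at $0$, gives the whole-space log-correlated field up to an additive constant. For $d=2$ this is the Gaussian free field. By conditioning, we may treat $\psi$ as deterministic.

\subsubsection{The metric}
A metric on $\R^d$ is \emph{continuous} if it induces the Euclidean topology. Given a continuous length metric $D$ and a continuous function $f$, we write $e^f\cdot D$ for the length metric in which a path $P$, parameterized by $D$-length, has length $\int e^{f(P(t))}dt$.

\begin{defn}\label{axioms}
An \emph{exponential metric} with parameter $\xi>0$ is a measurable map $\mathsf h\mapsto D_{\mathsf h}$ from distributions to continuous metrics with the following properties. In (I)--(IV), $\mathsf h$ is $h_{0,1}$ plus any random continuous function, and the statements hold almost surely.
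\begin{enumerate}[label=(\Roman*)]
\item $D_{\mathsf h}$ is a length metric.
\item For each deterministic open $U$, the internal metric of $D_{\mathsf h}$ on $U$ is determined by $\mathsf h|_U$.
\item $D_{\mathsf h+f}=e^{\xi f}\cdot D_{\mathsf h}$ simultaneously for all continuous $f$.
\item $D_{\mathsf h(\cdot+z)}=D_{\mathsf h}(\cdot+z,\cdot+z)$ for each deterministic $z$.
\item There are $\Lambda\ge1$, $q>\sqrt{2d}$, and constants $\mathfrak c_r>0$ with $\mathfrak c_1=1$ such that
\[
\mathfrak c_{\delta r}\ge\Lambda^{-1}\delta^\Lambda\mathfrak c_r\quad\text{and}\quad\mathfrak c_r\le\Lambda r^{\xi q}\qquad\text{for all dyadic }\delta,r.
\]
Moreover, the laws of $\mathfrak c_r^{-1}D_{h_{0,r}}(r\,\cdot,r\,\cdot)$ belong to a compact set $\mathcal K$ of laws on continuous metrics, for the local uniform topology.
\end{enumerate}
We call $(d,\mathfrak k,\xi,q,\Lambda,\mathcal K)$ the \emph{data} of the metric.
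\end{defn}

These are the axioms of a weak LQG metric from \cite{DFGPS}. For $d=2$ they are satisfied by the LQG metric of \cite{DDDF,GMuniq}. For general $d$ and $\gamma\in(0,\sqrt{2d})$, Contreras Hip and Zhuang \cite{CHZ} showed that the subsequential limits of \cite{DGZ} are metrics of this kind, with $\mathfrak c_r=r^{\xi Q+o(1)}$ and $Q=d/\gamma+\gamma/2>\sqrt{2d}$. Axiom (V) is usually phrased for the whole-space field minus its average on $\partial B_r$. Our form then follows from (III), because that field differs from $h_{0,r}$ by a continuous function whose rescaled law does not depend on $r$. We use nothing about the metric beyond Definition~\ref{axioms}.

A \emph{geodesic} is a path $P:[0,T]\to\R^d$ with $D_h(P(s),P(t))=|t-s|$ for all $s,t$. We often identify a path with its image. The symbols $\diam$ and $\dist$ refer to the Euclidean metric, and $\diam_D$ to a metric $D$.

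\subsection{Earlier work on confluence}
Confluence at a typical point was proved by Le Gall \cite{LG} for the Brownian map and by Gwynne and Miller \cite{GMconf} for LQG, where it was an input to the uniqueness of the metric \cite{GMuniq}. The geodesic frame and the number of geodesics between two points were studied in \cite{AKM,Gw}.

Statements about \emph{all} geodesics came later. Bates, Ganguly, and Hammond \cite[Thm.~1.18]{BGH} proved that two geodesics of the directed landscape, with endpoints in a compact set, intersect as soon as they are close enough. This was sharpened in \cite{Bh,Dau}. Miller and Qian \cite{MQ} proved strong confluence for the Brownian map, with a nearly optimal rate. Bhatia and Kavvadias \cite{BK} proved a qualitative version for subcritical LQG. All of these results are planar.

On the lattice, the closest work is that of Dembin, Elboim, and Peled \cite{DEP}, who showed that geodesics of planar first-passage percolation intersect if they stay near each other for long enough. They point out that this step does not need planarity. A lattice, however, has a smallest scale, at which being close is the same as meeting. In the continuum, infinitely many scales must be crossed.

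\subsection{Main results: strong confluence and confluence at a point}
The \emph{geodesic frame} is the union of all geodesics with their endpoints removed.

\begin{thm}\label{strong}
There are $\beta>0$ and $N<\infty$, depending only on the data, for which the following hold almost surely.
\begin{enumerate}[label=\textup{(\alph*)}]
\item For every $R$ there is $\eps_0>0$ with this property. If $\eps\le\eps_0$, and $P:[0,T]\to B_R$ and $P'$ are geodesics with $\sup_tD_h(P(t),P')\le\eps$, then $P(t)\in P'$ whenever $\eps^\beta<t<T-\eps^\beta$.
\item If $P:[0,T]\to\R^d$ is a geodesic and $0<u<v<T$, then $P|_{[u,v]}$ is the only geodesic from $P(u)$ to $P(v)$.
\item For all $R,\delta>0$, the union of $P([\delta,T-\delta])$ over all geodesics $P:[0,T]\to B_R$ is covered by finitely many geodesics. In particular, the geodesic frame has $D_h$-Hausdorff dimension one.
\item No two points are joined by more than $N$ geodesics.
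\end{enumerate}
\end{thm}

As in \cite{BasuGH,BGH}, the \emph{difference profile} of $x_1,x_2$ is the function $y\mapsto D_h(x_2,y)-D_h(x_1,y)$.

\begin{thm}\label{point}
For any fixed $z\in\R^d$, the following hold almost surely.
\begin{enumerate}[label=\textup{(\alph*)}]
\item There are arbitrarily small $r$ for which some point of $\partial B_{2r}(z)$ lies on every geodesic from $B_r(z)$ to $\R^d\setminus B_{3r}(z)$. For every $\rho>0$, all geodesics from $z$ to $\R^d\setminus B_\rho(z)$ share an initial segment of positive length.
\item Every difference profile is locally constant outside a closed set of Lebesgue measure zero.
\end{enumerate}
\end{thm}

\begin{remark}
To our knowledge, both theorems are new for every $d\ge3$, and the polynomial rate in Theorem~\ref{strong}(a) is also new for planar LQG with $\gamma\ne\sqrt{8/3}$. Our $\beta$ is small, and we do not claim that it is optimal. The critical and supercritical phases are excluded by (V).
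\end{remark}

\subsection{Comments on the proofs, and key inputs}
The argument of \cite{BGH} runs as follows. Two close but disjoint geodesics force an unlikely event in each of several time slabs. The slabs are independent, and the product of the probabilities beats a union bound over the locations of the geodesics. The bound for a single slab is Hammond's estimate \cite{Ham}, recently shown to be sharp \cite{DS}, and it comes from exact solvability.

We keep this scheme of repeated trials and a union bound, but use it to prove that the distance between two geodesics \emph{contracts}. Let $\gamma$ be the geodesic between two points of a fine net, and let $P$ be any geodesic that often comes within $\Delta$ of $\gamma$.
\begin{itemize}
\item Among sufficiently many separated stretches of $P$, there is one on which $P$ stays nearly this close to $\gamma$ on average (Proposition~\ref{thin}).
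\item On such a stretch, $P$ often comes within $\Delta^{1+\theta}$ of $\gamma$ (Proposition~\ref{contract}).
\item Both statements fail with probability smaller than any prescribed power of $\Delta$. They therefore hold for all net points and all small $\Delta$, and iteration shows that $P$ meets $\gamma$.
\item Every geodesic has a piece that is close to such a $\gamma$ (Proposition~\ref{ties}).
\end{itemize}
The proof of Proposition~\ref{contract} adapts the method of \cite{DEP}, which combines conditioning on a geodesic, the Harris inequality, concentration, and a small shift of the weights. Proposition~\ref{ties} and Lemma~\ref{unique} are versions of the bump function arguments in \cite{MQsle,Gw}. Looking for a bottleneck at infinitely many scales, as we do for Theorem~\ref{point}, follows \cite{GMconf}.

\subsubsection{Regularity}
In the plane, crossings of an annulus are connected by a circuit. Property (ii) below is our substitute.

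\begin{defn}\label{regdef}
Let $\chi,r_0\in(0,1)$ and $R\ge1$. A continuous length metric $D$ is \emph{$(R,r_0)$-regular} if the following hold for all $z\in B_{R+2}$.
\begin{enumerate}[label=(\roman*)]
\item If $|z-w|\le r_0$, then $|z-w|^{1/\chi}\le D(z,w)\le|z-w|^\chi$.
\item If $r\le r_0$, and $A_1,A_2$ are paths with $\diam A_i\ge r$ that both meet $B_{r\log(1/r)}(z)$, then
\[
D(A_1,A_2)\le\exp\big(\log^{3/4}(1/r)\big)\diam_D A_1 .
\]
\end{enumerate}
\end{defn}

\begin{lemma}\label{regular}
There is $\chi\in(0,1)$, depending only on the data, such that for all $R$ and $\Psi$, the probability that $D_h$ is $(R,r_0)$-regular tends to $1$ as $r_0\to0$. The convergence is uniform over metrics with the same data and over $\psi$ with $|\psi|\le\Psi$ on $B_{R+3}$.
\end{lemma}

With this $\chi$, set
\[
\theta=\frac1{100d},\qquad\kappa=\frac{\theta\chi^2}{10d},\qquad\kappa'=\kappa\Big(1-\frac\theta2\Big),\qquad\kappa_0=\frac{\kappa\chi^2}{2},\qquad\beta=\frac{\kappa_0}{4}.
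\]

\subsubsection{Estimates for nearly optimal paths}
In the next three propositions, $R$ and $r_0$ are fixed, and ``regular'' means $(R,r_0)$-regular. The number $\Delta$ is dyadic and smaller than a constant depending only on the data, $R$, $r_0$, and the parameter $K$ or $M$.

\begin{prop}\label{ties}
Let $X,Y\subset\R^d$ be compact and let $K\ge1$. The following event has probability at most $\Delta^{K/2}$. The metric $D_h$ is regular, $D_h(X,Y)\ge\Delta^\kappa$, and there are paths $P_0,\dots,P_K$ from $X$ to $Y$ of length at most $D_h(X,Y)+\Delta$, and points $p_j\in P_j\cap B_{R+1}$ for $1\le j\le K$, such that $D_h(p_j,P_k)\ge\Delta^\kappa$ whenever $k\ne j$.
\end{prop}

Let $\gamma_{x,y}$ denote the geodesic from $x$ to $y$ when there is exactly one.

\begin{defn}
A point is \emph{$\Delta$-deep} if it belongs to $B_{R+1}$ and is the midpoint of a geodesic of length $2\Delta^{\kappa_0}$. Suppose that $\gamma=\gamma_{x,y}$ exists and has length in $[2\Delta^{\kappa_0},1]$. A \emph{$\Delta$-detour} of $\gamma$ is a geodesic $P$ of length in $[\Delta^\kappa/2,\Delta^\kappa]$ whose points are all $\Delta$-deep, and whose endpoints are within $D_h$-distance $\Delta$ of $\gamma$. It is \emph{thin} if
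\[
\int D_h(P(t),\gamma)\,dt\le\Delta^{1-\theta}.
\]
\end{defn}

\begin{prop}\label{thin}
Let $x,y\in B_{R+1}$ and $K\ge1$. The following event has probability at most $\Delta^{\theta K/2}$. The metric $D_h$ is regular, and $\gamma_{x,y}$ has $K$ $\Delta$-detours at mutual $D_h$-distance at least $\Delta^{\kappa'}/(2K)$, none of which is thin.
\end{prop}

\begin{prop}\label{contract}
Let $x,y\in B_{R+1}$ and $M\ge1$. The following event has probability at most $\Delta^M$. The metric $D_h$ is regular, and some thin $\Delta$-detour of $\gamma_{x,y}$ has a subarc of length $\Delta^\theta$ at $D_h$-distance greater than $\Delta^{1+\theta}$ from $\gamma_{x,y}$.
\end{prop}

\subsection{Organization}
\begin{itemize}
\item Section~\ref{prelim} proves Lemma~\ref{regular} and reduces the randomness to finitely many Gaussians.
\item Section~\ref{inputs} proves Propositions~\ref{ties}, \ref{thin}, and~\ref{contract}.
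\item Section~\ref{strongsec} carries out the union bound and the iteration, proving Theorem~\ref{strong}.
\item Section~\ref{pointsec} deduces Theorem~\ref{point}.
\end{itemize}
Constants $c,C>0$ may change from line to line. Probability spaces are complete, so that events asserting the existence of paths are measurable.

\section{Preliminary facts concerning the metric}\label{prelim}

\subsection{Regularity and deep points}

\begin{proof}[Proof of Lemma~\ref{regular}]
Let $r$ be small and dyadic, put $L=\log(1/r)$, and let $\rho$ be dyadic with $\rho\le r/L^3<2\rho$. Call $v\in\rho\Z^d$ \emph{good} if the metric $\mathfrak c_\rho^{-1}D_{h_{0,\rho}}$ has the following two properties. Any two points of $S_v=v+[-\rho,\rho]^d$ are joined inside $S'_v=v+(-2\rho,2\rho)^d$ by a path of length at most $C_0$. Every path from $S_v$ to $\partial S'_v$ has length at least $1/C_0$.

By (IV) and (V), $v$ is good with probability tending to $1$ as $C_0\to\infty$, uniformly in $\rho$. For the first property, note that nearly shortest paths between sufficiently close points of $S_v$ cannot reach $\partial S_v'$, and concatenate such paths. By (II), the good sites form a finitely dependent percolation. For large $C_0$ it dominates a highly supercritical Bernoulli percolation \cite{LSS}.

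Consider a cube $U$ of side $20drL$ centered at a point of $r\Z^d\cap B_{R+5/2}$. It contains at most $CL^{4d}$ sites. By the standard Peierls argument (see \cite{DP}), outside an event of probability $e^{-cL^3}$ there is a connected set of good sites in $U$ that meets every connected set of sites in $U$ of diameter at least $r/4$.

Let $f=h_{\rho,1}+\psi$, and let $f_+$ and $f_-$ be its maximum and minimum on the $r$-neighborhood of $U$. The increments of $h_{\rho,1}$ on this set have variance at most $C\log L$. The Dudley and Borell--TIS inequalities give $f_+-f_-\le L^{2/3}$ outside an event of probability $\exp(-cL^{4/3}/\log L)$. For fixed $q'\in(\sqrt{2d},q)$, they also give $|f|\le q'\log(1/\rho)$ on $B_{R+3}$ outside an event of probability $r^c$. These probabilities are summable over $U$ and $r$. We may therefore assume that none of the exceptional events occurs for small $r$.

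Let $z\in B_{R+2}$, and let $A_1,A_2$ be paths of diameter at least $r$ meeting $B_{3rL}(z)$. Each has a subpath of diameter at least $r/2$ in a common cube $U$. The sites $v$ for which $S_v$ meets such a subpath form a connected set. Hence $A_1$ and $A_2$ are joined through good cubes, and by (III) the joining path has $D_h$-length at most
\begin{equation}\label{up}
CL^{4d}\mathfrak c_\rho e^{\xi f_+}\le r^{c}.
\end{equation}
Here we used (V) and $q'<q$. Moreover, $A_1$ meets both $S_v$ and $\partial S_v'$ for some good $v\in U$, so
\begin{equation}\label{down}
\diam_{D_h}A_1\ge C_0^{-1}\mathfrak c_\rho e^{\xi f_-}\ge r^{C}.
\end{equation}
Thus $D_h(A_1,A_2)\le\exp(CL^{2/3})\diam_{D_h}A_1$. Rounding a general $r$ down to a dyadic number gives (ii). The lower bound in (i) follows from \eqref{down} and (I).

For the upper bound, apply \eqref{up} to two line segments near $z$ at distance $r$ from each other. This gives a path $A_r(z)$ that meets $B_{3r}(z)$, has diameter at least $r$, and has length at most $r^c$. By \eqref{up} again, $D_h(A_r(z),A_{r/2}(z))\le r^c$. Summing over scales and using the continuity of $D_h$ gives $D_h(z,A_r(z))\le Cr^c$. The same applies to any $w$ with $|z-w|\le r$, and $D_h(A_r(z),A_r(w))\le r^c$. Hence $D_h(z,w)\le Cr^c$.
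\end{proof}

For a regular metric, small metric balls centered in $B_{R+2}$ are relatively compact. Small distances are therefore realized by geodesics.

From now on $L=\log(1/\Delta)$ and $\lambda=\exp(L^{3/4})$. We write $U\lesssim V$ if $U\le\lambda^CV$ for small $\Delta$. The factor $\lambda^C$ absorbs powers of $L$ and is smaller than any negative power of $\Delta$.

\begin{lemma}\label{deep}
Let $D$ be regular, let $p$ be $\Delta$-deep, and let $\Delta^{3/\chi}\le r\le\Delta^{\kappa_0/\chi}$. If $A$ is a path with $\diam A\ge r$ and $\dist(p,A)\le Cr$, then $D(p,A)\lesssim\diam_DA$.
\end{lemma}

\begin{proof}
Take a geodesic of length $2\Delta^{\kappa_0}$ with midpoint $p$. By (i), each half has diameter at least $r$. By (ii), the two halves contain points $p_-$ and $p_+$ with $D(p_\pm,A)\lesssim\diam_DA$. Then $D(p,p_-)\le D(p_+,p_-)\lesssim\diam_DA$.
\end{proof}

\subsection{Reduction to finitely many Gaussians}\label{reduce}
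The spectral density of $h_{0,1}$ is a multiple of $\int_0^1t^{d-1}|\hat{\mathfrak k}(tk)|^2dt$, which is comparable to $(1+|k|)^{-d}$. Its Cameron--Martin norm $\|\cdot\|$ is thus equivalent to the Sobolev norm of $H^{d/2}(\R^d)$.

Fix a smooth $\phi:\R^d\to[0,1]$ that equals $1$ on $[-2,2]^d$ and is supported in $[-3,3]^d$. Let $\cI$ be the set of pairs $i=(z,r)$ with $r\ge\Delta^{2/\chi}$ dyadic and $z\in r\Z^d\cap B_{R+2}$. Put $\phi_i=\phi((\cdot-z)/r)$. There are at most $CL$ scales $r$, and at each scale a point lies in at most $7^d$ supports.

If $f=\sum a_i\phi_i$ involves a single scale, then $\|f\|^2\le C\|f\|_{L^2}\|f\|_{H^d}\le C\sum a_i^2$. In general, therefore, $\|\sum a_i\phi_i\|^2\le CL\sum a_i^2$. With $b=L^{-3}$, it follows that the covariance of $h$ dominates $(b/\xi)^2\sum\phi_i\otimes\phi_i$. On an enlarged probability space we can write
\[
h=h'+\frac b\xi\sum_{i\in\cI}g_i\phi_i ,
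\]
where the $g_i$ are standard Gaussians, independent of each other and of $h'$.

Let $[t]$ be the point of $[-L,L]$ nearest to $t$, and define
\[
D^g=\exp\Big(b\sum_i[g_i]\phi_i\Big)\cdot D_{h'},\qquad g\in\R^{\cI}.
\]
Write $\len_g$ for $D^g$-length. It is non-decreasing in $g$, and
\[
\tfrac12D^0\le D^g\le2D^0\qquad\text{for all }g.
\]
Call $g$ \emph{typical} if $\max|g_i|\le L-1$. This fails with probability smaller than any power of $\Delta$, and $D_h=D^g$ when it holds. So in Section~\ref{inputs} we fix $h'$, replace $D_h$ by $D^g$, and add to each event the condition that $g$ is typical.

When $\gamma=\gamma_{x,y}$ exists for $D^g$, let $\Gamma=\{i:\gamma\cap\supp\phi_i\ne\varnothing\}$.

\begin{lemma}\label{cond}
The pair $(\Gamma,g_\Gamma)$ determines $\gamma$ and its parameterization. Given this pair, the remaining coordinates are independent standard Gaussians conditioned on an increasing set.
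\end{lemma}

\begin{proof}
If $g$ and $g'$ give the same pair, then each of the two geodesics has the same length in $D^g$ as in $D^{g'}$. By uniqueness they coincide. Raising coordinates outside $\Gamma$ changes no length along $\gamma$ and shortens no path. It therefore preserves the pair.
\end{proof}

\subsection{Uniqueness of geodesics}

\begin{lemma}\label{unique}
For fixed $x,y$, there is almost surely at most one geodesic from $x$ to $y$. For fixed $x_1,y_1,x_2,y_2$, almost surely, if $\gamma_{x_1,y_1}$ and $\gamma_{x_2,y_2}$ exist and are disjoint, then at most one geodesic joins their midpoints.
\end{lemma}

\begin{proof}
We prove the second statement. The first is proved in the same way, with $x,y$ in place of the midpoints. Write $\gamma_k=\gamma_{x_k,y_k}$.

Two distinct geodesics between the midpoints form a simple closed curve over any maximal interval on which they disagree. This curve is not contained in the disjoint union of the arcs $\gamma_1$ and $\gamma_2$. Hence the following event occurs for some $\varphi\ge0$ in a fixed countable family of smooth bump functions: $\gamma_1$, $\gamma_2$, and one geodesic between the midpoints avoid $\supp\varphi$, while another such geodesic meets $\{\varphi>0\}$.

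Write $h=h''+t\varphi$, where $t$ is a non-degenerate Gaussian independent of $h''$, and fix $h''$. Suppose the event holds for two values $t<t'$. Geodesics for $t$ that avoid $\supp\varphi$ remain geodesics for $t'$. So the midpoints and their distance are the same for both values. But a geodesic for $t'$ that meets $\{\varphi>0\}$ is strictly shorter for $t$, a contradiction. The event thus holds for at most one value of $t$.
\end{proof}

\section{Proofs of input results}\label{inputs}

We work in the setting of Section~\ref{reduce}.

\subsection{Many near-ties are unlikely}

\begin{proof}[Proof of Proposition~\ref{ties}]
Let $r$ be the largest dyadic number with $4\sqrt d\,r<\Delta^{\kappa/\chi}$. On the event in question, let $i_j$ be an index of scale $r$ whose center is nearest to $p_j$. By regularity, $P_k$ avoids $\supp\phi_{i_j}$ for $k\ne j$, and $P_j$ has length at least $c\Delta^{\kappa/\chi^2}$ in $\{\phi_{i_j}=1\}$. In particular, the $i_j$ are distinct.

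Fix $i_1,\dots,i_K$ and all other coordinates of $g$. Suppose that the event occurs with these indices for two typical vectors $g$ and $g'$. In each case $P_0$ avoids all $K$ supports, so $|D^g(X,Y)-D^{g'}(X,Y)|\le\Delta$. If $t=g_{i_j}-g'_{i_j}>0$, then the path $P_j$ for $g$ shows that
\[
D^{g'}(X,Y)\le D^g(X,Y)+\Delta-cbt\Delta^{\kappa/\chi^2}.
\]
Thus $t\lesssim\Delta^{1-\kappa/\chi^2}$, and each of the $K$ coordinates is confined to an interval of this length. There are at most $C\Delta^{-d\kappa/\chi}$ choices for each index. Since $1-\kappa/\chi^2-d\kappa/\chi>1/2$, a union bound completes the proof.
\end{proof}

\subsection{One of many detours is thin}
We raise the field near each detour, away from $\gamma$, by an amount comparable to the distance from $\gamma$. The detours then behave as independent trials.

\begin{proof}[Proof of Proposition~\ref{thin}]
Suppose that $P_1,\dots,P_K$ are detours as in the statement. Choose dyadic $r_j$ with $r_j/2<\diam P_j\le r_j$. By regularity, $c\Delta^{\kappa/\chi}\le r_j\le2\Delta^{\kappa\chi}$. Choose a cube $S_j=z_j+[-2r_j,2r_j]^d$ containing $P_j$, with $z_j\in r_j\Z^d$. There are at most $C\Delta^{-d\kappa/\chi}$ possibilities for each $S_j$.

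For $i=(z,r)$, let $w_i\le1$ be the length of $\gamma$ inside $B_{30\sqrt d\,r}(z)$. By bounded overlap at each scale, $\sum_iw_i\le CL$. Define $w^j\in\R^{\cI}$ by setting $w^j_i=w_i$ if $i\notin\Gamma$, $r\le r_j$, and $\supp\phi_i$ meets $S_j$, and $w^j_i=0$ otherwise. Put $f_j=\sum_iw^j_i\phi_i$. These objects depend only on $(\Gamma,g_\Gamma)$ and $S_j$.

\begin{claim}\label{fj}
We have $f_k=0$ on $P_j$ for $k\ne j$, and $\int f_j(P_j(t))\,dt\gtrsim\Delta^{1-\theta}$.
\end{claim}

If $f_k(p)>0$ for some $p\in P_j$, then $\dist(p,P_k)\le Cr_k$. Lemma~\ref{deep} gives $D^g(p,P_k)\lesssim\Delta^\kappa$, which contradicts the separation of the detours. This proves the first assertion.

Next, $\dist(P_j,\gamma)\le r_j$. Otherwise, a geodesic from the first endpoint of $P_j$ to $\gamma$ would have diameter at least $r_j$ and length at most $\Delta$. Lemma~\ref{deep}, applied to this geodesic and the second endpoint, would give $\Delta^\kappa\lesssim\Delta$.

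Now let $p\in P_j$ and $\rho=\dist(p,\gamma)\le2r_j$. If $\rho<\Delta^{1/\chi}$, then $D^g(p,\gamma)\le\Delta$. Otherwise, take a dyadic $r$ with $10\sqrt d\,r\le\rho<20\sqrt d\,r$, and let $i=(z,r)$ have its center nearest to $p$. Then $\phi_i(p)=1$, $i\notin\Gamma$, and $w_i^j=w_i$. Since $\diam\gamma\ge\Delta^{\kappa_0/\chi}$, the ball $B_{30\sqrt d\,r}(z)$ contains a subpath of $\gamma$ of diameter at least $r$. Lemma~\ref{deep} gives $D^g(p,\gamma)\lesssim w_i\le f_j(p)$. As $P_j$ is not thin, integrating over $P_j$ proves the claim.

Fix $S_1,\dots,S_K$ and condition on $(\Gamma,g_\Gamma)$. Let $\mu$ be the standard Gaussian measure on the remaining coordinates, and let $\mathcal U$ be the increasing set from Lemma~\ref{cond}. Let $\cB\subset\mathcal U$ be the set on which $g$ is typical and the event occurs with these cubes.

For $a\in[0,L^{-3}]^K$, put $w(a)=\sum_ja_jw^j$. Then $\cB+w(a)\subset\mathcal U$. Since $\|w(a)\|_1\le CKL^{-2}$, the shift by $w(a)$ changes the Gaussian density at a typical point by a factor of at most $2$. Thus
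\begin{equation}\label{shift}
\mu(\cB+w(a))\ge\tfrac12\mu(\cB).
\end{equation}

Suppose that $g+w(a)=g'+w(a')$ with $g,g'\in\cB$, and that $t=a'_j-a_j>0$. Let $P_j$ be the detour for $g$, with endpoints within $\Delta$ of $\gamma(u)$ and $\gamma(v)$. The path $\gamma$ is also a $D^{g'}$-geodesic, with the same parameterization. Claim~\ref{fj} therefore gives
\[
|v-u|-8\Delta\le\len_{g'}P_j\le\len_gP_j-\lambda^{-C}t\Delta^{1-\theta}\le|v-u|+2\Delta-\lambda^{-C}t\Delta^{1-\theta}.
\]
So $t\lesssim\Delta^\theta$. Each point of $\mathcal U$ thus lies in $\cB+w(a)$ only for a set of $a$ of volume $\lesssim\Delta^{\theta K}$. Integrating \eqref{shift} over $a$ gives $\mu(\cB\mid\mathcal U)\lesssim\Delta^{\theta K}$. Since $\theta-d\kappa/\chi>\theta/2$, a union bound over the cubes finishes the proof.
\end{proof}

\subsection{A thin detour comes much closer}
Here we prove Proposition~\ref{contract}. A detour that keeps away from $\gamma$ sees Gaussian variables that $\gamma$ does not see. We show that their fluctuations prevent the detour from keeping pace with $\gamma$. Set
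\[
s=\Delta^{1+2\theta},\quad w=\Delta^{1-4\theta},\quad\ell=\Delta^{3/4},\quad n=\Big\lfloor\frac{\Delta^\theta}{2\ell}\Big\rfloor,\quad a=\Delta^{1/8+3d\theta},\quad E=n\Delta^{0.98},\quad G=n\Delta^{0.95}.
\]

\subsubsection{Step 1: Define passage times that avoid the geodesic}
Fix a dyadic $r\in[\Delta^{2/\chi},2s^\chi]$ and a time $t_0\in\Delta\Z\cap[0,1]$. Put $t_j=t_0+j\ell$.

Call an index $i$ of scale $r$ \emph{active} if $\supp\phi_i$ contains a path of diameter at least $r/2$ and $D^0$-length at most $2s$. Choose a point $o_i$ on such a path. The set $\cA$ of active indices does not depend on $g$. We condition on the coordinates outside $\cA$, and write $\len_v$ for length when the active coordinates equal $v\in\R^{\cA}$. Let $\mu$ be the standard Gaussian measure on $\R^{\cA}$, with expectation $\mu[\cdot]$.

Suppose that $\gamma=\gamma_{x,y}$ exists and has length at least $t_n$. For $0\le j<n$, let
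\begin{align*}
\cA_j&=\{i\in\cA\setminus\Gamma:D^0(o_i,\gamma(t_j))\le6\ell\},\\
\cC_j&=\{(z,r)\in\cA\setminus\Gamma:|z-\gamma(t)|\le5r\Delta^{-6\theta}\text{ for some }t\in\Delta\Z\cap[t_j,t_{j+1}]\}.
\end{align*}
Since $\gamma$ is a geodesic, each index belongs to at most $25$ of the sets $\cA_j$. Also,
\begin{equation}\label{cj}
a^2|\cC_j|\le Ca^2(\ell/\Delta)\Delta^{-6d\theta}=C.
\end{equation}

A path $\pi$, with endpoints $\pi_-$ and $\pi_+$, is \emph{$j$-admissible} if its $D^0$-length is at most $2\ell$ and it avoids $\supp\phi_i$ for all $i\in\cA\setminus\cA_j$. Let $X_j(v)$ be the smaller of $2D^0(\gamma(t_j),\gamma(t_{j+1}))$ and
\[
\inf\big\{2D^0(\gamma(t_j),\pi_-)+\len_v\pi+2D^0(\pi_+,\gamma(t_{j+1})):\pi\text{ is $j$-admissible}\big\}.
\]
The function $X_j$ is determined by $(\Gamma,g_\Gamma)$. It is non-decreasing, takes values in $[0,4\ell]$, depends only on the coordinates in $\cA_j$, and is $C\ell$-Lipschitz. Define
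\[
Y_1(v)=\sum_j(X_j(v)-\ell)_+,\qquad Y_2(v)=\sum_j\big(X_j(v-a\mathbf 1_{\cC_j})-\ell\big),\qquad\cB=\{Y_1\le E,\ Y_2\le-G\}.
\]
The set $\cB$ is decreasing and depends only on the coordinates in $\cA\setminus\Gamma$. By Cauchy--Schwarz and the bounded overlap of the $\cA_j$, both $Y_1$ and $Y_2$ are $C\ell\sqrt n$-Lipschitz. For any function $Y$ with such a Lipschitz constant, Gaussian concentration gives
\begin{equation}\label{conc}
\mu(|Y-\mu[Y]|>E)\le2\exp\big(-cE^2/(n\ell^2)\big)\le\exp(-\Delta^{-1/4}).
\end{equation}

\subsubsection{Step 2: Relate the detour to the set $\cB$}

\begin{claim}\label{witness}
If $g$ is typical and the event of Proposition~\ref{contract} occurs, then for some $(r,t_0)$ we have $\gamma(t_0),\gamma(t_n)\in B_{R+2}$ and $g_{\cA}\in\cB$.
\end{claim}

\begin{proof}
Write $D=D^g$. Let $P$ be the thin detour, oriented so that its first and last points are within $\Delta$ of $\gamma(u)$ and $\gamma(u')$ with $u\le u'$. Its length differs from $u'-u$ by at most $2\Delta$. Parameterize it starting at time $u$.

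If $D(P(t),\gamma(t'))=\delta$, then the triangle inequality at the two ends gives $|t-t'|\le\delta+3\Delta$. Hence the $2$-Lipschitz function $e(t)=D(P(t),\gamma(t))$, defined for the times $t\le u'$ of $P$, satisfies
\[
e(t)\le2D(P(t),\gamma)+3\Delta,\qquad\int e(t)\,dt\le3\Delta^{1-\theta}.
\]
Let $I$ be the time interval of the subarc in the proposition. By averaging over $t_0$ and then rounding, we can choose $t_0\in\Delta\Z$ with $[t_0,t_n]\subset I\cap[u,u']$ and
\begin{equation}\label{esum}
\sum_{j=0}^ne(t_j)\le3\Delta^{1-\theta}/\ell+2(n+1)\Delta\le Cn\Delta^{0.99}.
\end{equation}
In particular, $\gamma(t_0),\gamma(t_n)\in B_{R+2}$.

Consider any of the allowed scales $r$. Suppose that $P(t)\in\supp\phi_i$, with $t\in I$ and $i$ active. Lemma~\ref{deep} gives $D(P(t),o_i)\lesssim s$. If $i$ belonged to $\Gamma$, then Definition~\ref{regdef}(ii) would give $D(\gamma,o_i)\lesssim s$, contradicting $D(P(t),\gamma)>\Delta^{1+\theta}$. Thus $i\notin\Gamma$. It follows that $P|_{[t_j,t_{j+1}]}$ is $j$-admissible whenever $e(t_j)\le\ell$. Using $X_j\le4\ell$ for the other $j$, we obtain
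\begin{equation}\label{xj}
X_j(g_{\cA})\le\ell+4e(t_j)+4e(t_{j+1})\qquad\text{for all }j.
\end{equation}
By \eqref{esum}, $Y_1(g_{\cA})\le E$.

We now choose $r$. The set $\{e>\Delta^{1-3\theta}/2\}$ has measure at most $6\Delta^{2\theta}$, which is much smaller than $n\ell$. So there are at least $cn\ell/w$ disjoint intervals $[t,t+w]$, each inside some $[t_j,t_{j+1}]$, with $t\in\Delta\Z$ and $e(t)\le\Delta^{1-3\theta}$.

For such an interval, put $\rho=\diam P([t,t+w])$. Then $|P(t)-\gamma(t)|\le\rho$. Otherwise Lemma~\ref{deep}, applied to $P(t+w)$ and a geodesic from $P(t)$ to $\gamma(t)$, would give $w\lesssim\Delta^{1-3\theta}$.

The arc $P([t,t+w])$ is covered by at most $2w/s=2\Delta^{-6\theta}$ subarcs of length $s$. One of them, $A$, has $\diam A\ge\rho\Delta^{6\theta}/2$. Take a dyadic $r$ with $r/2<\diam A\le r$. By regularity it is an allowed scale. Let $i=(z,r)$ have its center nearest to a point of $A$. Then $\phi_i=1$ on $A$, the index $i$ is active, and
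\[
|z-\gamma(t)|\le2\rho+\sqrt d\,r\le5r\Delta^{-6\theta}.
\]
We have seen that $i\notin\Gamma$, so $i\in\cC_j$ for this $r$.

There are at most $CL$ scales. For one of them, the arcs $A$ of that scale have total length $\gtrsim n\ell\Delta^{6\theta}$. Fix this $r$. Subtracting $a\mathbf 1_{\cC_j}$ from the typical vector $g$ multiplies the length of each such arc in the $j$th window by at most $e^{-ab}$. This gain may be subtracted from the right side of \eqref{xj}, even when $e(t_j)>\ell$, because it is at most $\ell$. Hence
\[
Y_2(g_{\cA})\le Cn\Delta^{0.99}-\lambda^{-C}n\Delta^{7/8+(3d+6)\theta}\le-G,
\]
since $7/8+(3d+6)\theta\le0.935$.
\end{proof}

\subsubsection{Step 3: Bound the mean passage times from below}

\begin{claim}\label{means}
Fix $(r,t_0)$. Outside an event of probability at most $\Delta^{-C}\exp(-\Delta^{-1/4})$, if $D^g$ is regular and $\gamma(t_0),\gamma(t_n)\in B_{R+2}$, then
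\begin{equation}\label{star}
\sum_j\mu[X_j]\ge n\ell-2E.
\end{equation}
\end{claim}

\begin{proof}
A \emph{chain} from $p$ to $p'$ is a finite sequence of paths and jumps leading from $p$ to $p'$. We require that its paths have total $D^0$-length at most $2n\ell$, of which at most $50\ell$ lies in any one active support. A path $\pi$ costs $\len_v\pi$, and a jump costs twice the $D^0$-distance between its ends. Let $Z_{p,p'}(v)$ be the infimum of the costs of chains. This function does not depend on $\gamma$, and $Z_{p,p'}(g_{\cA})\ge D^g(p,p')$.

The partial derivatives of the cost of a chain are each at most $C\ell$, and their sum is at most $Cn\ell$. Thus $Z_{p,p'}$ is $C\ell\sqrt n$-Lipschitz in $v$. It is also $2$-Lipschitz in each endpoint with respect to $D^0$. Apply \eqref{conc} to all pairs in a Euclidean net of mesh $\Delta^{2/\chi}$. Outside an event of the stated probability, regularity then gives
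\[
D^g(p,p')\le\mu[Z_{p,p'}]+2E\qquad\text{for all }p,p'\in B_{R+2}.
\]
Take $p=\gamma(t_0)$ and $p'=\gamma(t_n)$, so that the left side is $n\ell$. Each index lies in at most $25$ of the sets $\cA_j$, so competitors for $X_0,\dots,X_{n-1}$ concatenate to a chain. Hence $Z_{p,p'}(v)\le\sum_jX_j(v)$ for every $v$, and \eqref{star} follows.
\end{proof}

\subsubsection{Step 4: Use the Harris inequality}

\begin{claim}\label{small}
If \eqref{star} holds, then $\mu(\cB)\le\exp(-\Delta^{-1/4})$.
\end{claim}

\begin{proof}
Otherwise \eqref{conc} gives $\mu[Y_1]\le2E$ and $\mu[Y_2]\le E-G$. By the first bound and \eqref{star},
\[
\sum_j\mu[|X_j-\ell|]=2\mu[Y_1]-\sum_j\mu[X_j-\ell]\le6E.
\]
Let $\zeta_j$ be the density of the law of $v-a\mathbf 1_{\cC_j}$ with respect to $\mu$. By \eqref{cj}, $\log\zeta_j$ is Gaussian with bounded mean and variance. So $\mu[\zeta_j\mathbf 1_{\{\zeta_j>\lambda\}}]\le\exp(-cL^{3/2})\le\Delta$. Therefore
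\[
G-E\le|\mu[Y_2]|\le\sum_j\mu\big[\zeta_j|X_j-\ell|\big]\le6\lambda E+4n\ell\Delta .
\]
This is false for small $\Delta$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{contract}]
Fix $(r,t_0)$. Condition on the coordinates outside $\cA$ and on $(\Gamma,g_\Gamma)$. This determines $\cB$, and whether \eqref{star} holds. By Lemma~\ref{cond}, the coordinates in $\cA\setminus\Gamma$ are independent Gaussians conditioned on an increasing set. As $\cB$ is decreasing, the Harris inequality \cite{Har} bounds the conditional probability of $\{g_{\cA}\in\cB\}$ by $\mu(\cB)$.

Now combine Claims~\ref{witness}--\ref{small}, and sum over the at most $CL/\Delta$ pairs $(r,t_0)$. The probability that $g$ is typical and the event occurs is at most $\Delta^{-C}\exp(-\Delta^{-1/4})$.
\end{proof}

\section{Proof of Theorem~\ref{strong}}\label{strongsec}

Let $\cN(\Delta)=\delta\Z^d\cap B_{R+1}$, where $\delta$ is the smallest dyadic number that is at least $\Delta^{3/(\kappa\chi)}$. These nets increase as $\Delta$ decreases. Put $M=1+6d/(\kappa\chi)$ and $K=\lceil2M/\theta\rceil$.

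Let $\cE=\cE(R,r_0,\Delta_*)$ be the event on which the following hold:
\begin{itemize}
\item $D_h$ is $(R,r_0)$-regular;
\item the conclusions of Lemma~\ref{unique} hold for all points with rational coordinates;
\item for every dyadic $\Delta\le\Delta_*$ and all $x,y\in\cN(\Delta)$, none of the events in Propositions~\ref{ties} (with $X=\{x\}$ and $Y=\{y\}$), \ref{thin}, and~\ref{contract} occurs.
\end{itemize}
For small $\Delta_*$, a union bound gives
\begin{equation}\label{goodevent}
\P(\cE)\ge\P(D_h\text{ is $(R,r_0)$-regular})-C\Delta_*.
\end{equation}
By Lemma~\ref{regular}, almost surely, for every integer $R$ the event $\cE$ occurs for some $r_0$ and $\Delta_*$. We argue deterministically on $\cE$ and write $D=D_h$. In this section, distances are measured in $D$, and ``small'' means smaller than a constant depending on the data, $R$, $r_0$, and $\Delta_*$.

\subsection{Nearby geodesics must meet}

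\begin{lemma}\label{meet}
Let $\Delta$ be small and $x,y\in\cN(\Delta)$. Suppose that $\gamma=\gamma_{x,y}$ exists and has length in $[2\Delta^{\kappa_0},1]$. Let $P$ be a geodesic of length at least $\Delta^{\kappa'}$ whose points are all $\Delta$-deep. If every subarc of $P$ of length $\Delta^\kappa/4$ comes within $\Delta$ of $\gamma$, then $P$ meets $\gamma$.
\end{lemma}

\begin{proof}
Choose $K$ subarcs of $P$ of length $\Delta^\kappa$ at mutual distance at least $\Delta^{\kappa'}/(2K)$. The first and last quarters of each come within $\Delta$ of $\gamma$, so each contains a $\Delta$-detour. By the definition of $\cE$, one of these detours, $P'$, is thin. For the same reason, every subarc of $P'$ of length $\Delta^\theta$ comes within $\Delta^{1+\theta}$ of $\gamma$.

Let $\Delta'$ be the dyadic number in $[\Delta^{1+\theta},2\Delta^{1+\theta})$. Since $(1+\theta)\kappa'>\kappa$ and $(1+\theta)\kappa<\theta$, the pair $(P',\Delta')$ satisfies the hypotheses of the lemma, with the same $\gamma$. Iterating gives $D(P,\gamma)=0$, and both sets are compact.
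\end{proof}

\begin{lemma}\label{share}
Let $\eps$ be small, and let $P$ be a geodesic in $B_R$ of length $\eps^\beta$. There are rational points $x,y$ such that $\gamma_{x,y}$ exists and lies within $\eps$ of $P$, and its midpoint belongs to every geodesic $P'$ with $\sup_tD(P(t),P')\le\eps$. This midpoint is an interior point of $P$.
\end{lemma}

\begin{proof}
Choose dyadic numbers $\Delta\in[5\eps,10\eps)$ and $\Delta_0$ with $\eps/4<\Delta_0^\kappa\le\eps/2$. Then $\cN(\Delta)\subset\cN(\Delta_0)$, and every point of $B_R$ is within $C\Delta^{3/\kappa}\le\Delta_0/20$ of $\cN(\Delta)$. Extend $P$ by geodesics of at most this length to a path $P_0$ between two points $x_0,y_0\in\cN(\Delta)$.

Choose $K$ subarcs of $P$ of length $\eps^{2\beta}$, at distance at least $\eps^\beta/(4K)$ from each other and from the ends of $P$. Let $\gamma_j$ be the geodesic between points of $\cN(\Delta)$ within $\Delta_0/20$ of the ends of the $j$th subarc. It exists by regularity, and it is unique. Form $P_j$ from $P_0$ by replacing the $j$th subarc with $\gamma_j$ and two short connecting geodesics. All of $P_0,\dots,P_K$ have length at most $D(x_0,y_0)+\Delta_0$.

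If every $\gamma_j$ had a point at distance greater than $\eps$ from $P$, then the event of Proposition~\ref{ties} would occur for $\Delta_0$. So some $\gamma=\gamma_j$ lies within $\eps$ of $P$, and hence within $2\eps$ of $P'$.

Let $A$ be the first or last quarter of $\gamma$. Mark points along $A$, including its ends, with gaps at most $\eps$. For the $k$th of them, choose a point $P'(u_k)$ within $2\eps$. Since $P'$ is a geodesic, $|u_{k+1}-u_k|\le5\eps$. The arc of $P'$ between the first and last of these times therefore lies within $5\eps$ of $A$, and it has length at least $\eps^{2\beta}/5$. As $2\beta<\kappa_0<\kappa'$, the middle third of this arc satisfies the hypotheses of Lemma~\ref{meet}.

Thus $P'$ meets $\gamma$ within $5\eps$ of its first quarter and within $5\eps$ of its last quarter. By uniqueness of $\gamma$, the path $P'$ contains the part of $\gamma$ in between. Taking $P'=P$ gives the last assertion.
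\end{proof}

\subsection{From meeting to merging}

\begin{proof}[Proof of Theorem~\ref{strong}]
We begin with (b). Choose $R$ with $P\subset B_R$. Take $\eps$ small with $\eps^\beta<\min(u,T-v)$ and $2\eps<v-u$. Apply Lemma~\ref{share} to the initial and final arcs of $P$ of length $\eps^\beta$. The two geodesics it provides are disjoint, and their midpoints lie on $P$, before time $u$ and after time $v$. By Lemma~\ref{unique}, only one geodesic joins these midpoints. The same then holds for $P(u)$ and $P(v)$.

For (a), we may assume $T>2\eps^\beta$. Lemma~\ref{share} gives times $u\in(0,\eps^\beta)$ and $v\in(T-\eps^\beta,T)$ with $P(u),P(v)\in P'$. By (b), $P([u,v])\subset P'$.

For (c), take $\eps\le\eps_0$ with $\eps^\beta<\delta$. The compact subsets of $\overline{B_R}$ are totally bounded for the $D$-Hausdorff distance. So there is a finite family of geodesics such that every geodesic in $B_R$ lies within $\eps$ of one of them. Now apply (a). The frame is thus covered by countably many geodesics. Since it contains a non-trivial geodesic, its dimension is one.

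For (d), take $N=K^2$. Suppose that $K^2+1$ distinct geodesics of length $T$ join $z$ to $w$, and choose $R$ so that $B_R$ contains them. For sufficiently small $\delta$, their restrictions to $[\delta,T-\delta]$ are distinct. By (b), the pairs $(P(\delta),P(T-\delta))$ are distinct as well. So some $K+1$ of the geodesics occupy distinct points at one of these two times.

Each of these points lies on only one of the $K+1$ geodesics, because the time at which a point is visited is its distance from $z$. Extend the geodesics to points of $\cN(\Delta)$ nearest to $z$ and $w$. For all sufficiently small $\Delta$, the event of Proposition~\ref{ties} then occurs, contrary to the definition of $\cE$.
\end{proof}

\begin{remark}\label{uniform}
By \eqref{goodevent} and Lemma~\ref{regular}, the probability that Theorem~\ref{strong}(a) holds for given $R$ and $\eps_0$ tends to $1$ as $\eps_0\to0$, with the same uniformity as in Lemma~\ref{regular}.
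\end{remark}

\section{Proof of Theorem~\ref{point}}\label{pointsec}

We may take $z=0$. Say that a metric has a \emph{gate at scale $r$} if some point of $\partial B_{2r}$ lies on every geodesic from $\partial B_r$ to $\partial B_{3r}$ that is contained in $\overline{B_{3r}}$.

\subsection{A gate has positive probability}

\begin{prop}\label{gate}
If $|\psi|\le\Psi$ on $B_6$, then $D_h$ has a gate at scale $1$ with probability at least $c>0$, where $c$ depends only on the data and $\Psi$.
\end{prop}

We raise the field on two thin shells, except near one chosen geodesic. This forces all crossing geodesics close to the chosen one, and Theorem~\ref{strong} makes them merge with it.

\begin{proof}
Write $D=D_h$, $X=\partial B_1$, $Y=\partial B_3$, and $T=D(X,Y)$. Let $\gamma:[0,T]\to\overline{B_3}$ be a geodesic from $X$ to $Y$. Choose $r_0<1/10$ small and put $m=r_0^{1/\chi}$. Then choose $\Delta$ so small that $\eps=\Delta^\kappa$ satisfies $\eps^\beta+3\eps<m/16$. By Lemma~\ref{regular}, Remark~\ref{uniform}, and Proposition~\ref{ties} with $K=1$, we can arrange that the following hold with probability at least $1/2$:
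\begin{enumerate}[label=(\roman*)]
\item $D$ is $(3,r_0)$-regular;
\item the conclusion of Theorem~\ref{strong}(a) holds for $R=3$ and this $\eps$;
\item if a path from $X$ to $Y$ has length at most $T+\Delta$, then each of its points in $B_4$ is within $D$-distance $\eps$ of $\gamma$.
\end{enumerate}
We work on this event. Let $t_*$ be the first time at which $\gamma$ hits $\partial B_2$. By (i), $m\le t_*\le T-m$.

\smallskip
\emph{Step 1: Build the walls.} Fix $\delta<r_0/4$ with $(3\delta)^\chi<m/4$. Let
\[
W_1=\{1+2\delta\le|x|\le1+3\delta\},\qquad W_2=\{3-3\delta\le|x|\le3-2\delta\},
\]
and let $O$ be the open Euclidean $\delta$-neighborhood of $W_1\cup W_2$. Take a continuous $u:\R^d\to[0,1]$, supported in $O$ and equal to $1$ on $W_1\cup W_2$. For a large constant $H$, put
\[
F(x)=Hu(x)D(x,\gamma).
\]
By (i), the possible functions $F$ are uniformly bounded and equicontinuous. Given $\eta\in(0,1)$, there is therefore a deterministic finite family $\mathcal F$ of smooth functions supported in $O$, one of which, $f$, satisfies $|f-F|\le\eta$. We claim that $D'=D_{h+f}$ has a gate at $\gamma(t_*)$ if $H$ is large and $\eta$ is small. The constants below do not depend on $H$ or $\eta$.

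\smallskip
\emph{Step 2: Crossing geodesics stay near $\gamma$.} Let $P\subset\overline{B_3}$ be a $D'$-geodesic from $X$ to $Y$. By (i), any two points of $X$ are joined outside $O$ by a path of length at most $C$, and the same holds for $Y$. The path $\gamma$ has $D'$-length at most $e^{\xi\eta}T\le C$. So $P$ has $D'$-length at most $C$.

On the other hand, $P$ has $D$-length at least $\delta^{1/\chi}$ in each $W_k$. Hence there are points $p_k\in P\cap W_k$ with $F(p_k)\le C$, that is, $D(p_k,\gamma)\le C/H$. Join $p_k$ by a $D$-geodesic to a nearest point $\gamma(t_k)$ of $\gamma$. Along this geodesic $F\le F(p_k)$, so its $D'$-length is also at most $C/H$. Since $t_1=D(X,\gamma(t_1))$ and $T-t_2=D(\gamma(t_2),Y)$, for large $H$ we have $t_1<t_*<t_2$.

Let $\hat P$ be the arc of $P$ between $p_1$ and $p_2$. Its $D'$-length is at most $e^{\xi\eta}(t_2-t_1)+C/H$. As $f\ge-\eta$, its $D$-length is at most $e^{2\xi\eta}(t_2-t_1)+C/H$. Replace $\gamma|_{[t_1,t_2]}$ by $\hat P$ and the two connecting geodesics. For suitable $H$ and $\eta$, the resulting path has $D$-length at most $T+\Delta$. By (iii), $\hat P$ lies within $\eps$ of $\gamma$.

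\smallskip
\emph{Step 3: Crossing geodesics pass through $\gamma(t_*)$.} Since $\hat P$ is connected, it has a point $p$ within $\eps$ of both $\gamma([0,t_*])$ and $\gamma([t_*,T])$. Then $D(p,\gamma(t_*))\le3\eps$. The $D$-ball of radius $m$ about $\gamma(t_*)$ avoids $O$. So the arc of $P$ of length $m/4$ centered at $p$ is part of $\hat P$ and is a $D$-geodesic. By (ii), its middle half is a subarc of $\gamma$, and so it contains $\gamma(t_*)$. This proves the claim.

Consequently, there is a deterministic $f\in\mathcal F$ for which $D_{h+f}$ has a gate with probability at least $1/(2|\mathcal F|)$. By the Cameron--Martin theorem and Cauchy--Schwarz, $D_h$ has a gate with probability at least $e^{-\|f\|^2}/(2|\mathcal F|)^2$.
\end{proof}

\subsection{Gates at infinitely many scales}

\begin{proof}[Proof of Theorem~\ref{point}]
Fix $q'\in(\sqrt{2d},q)$. Since $\mathfrak c_rr^{-\xi q'}\to0$, there are infinitely many dyadic $r$ such that $\mathfrak c_{\delta r}\le\delta^{\xi q'}\mathfrak c_r$ for all dyadic $\delta$. For each such $r$, the map
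\[
\mathsf h\mapsto\mathfrak c_r^{-1}D_{\mathsf h(\cdot/r)}(r\,\cdot,r\,\cdot)
\]
is an exponential metric with data $(d,\mathfrak k,\xi,q',\Lambda,\mathcal K)$.

Up to an additive constant, $h(r\,\cdot)$ is the sum of a copy of $h_{0,1}$ and the independent function $(h_{r,1}+\psi)(r\,\cdot)-(h_{r,1}+\psi)(0)$. The supremum norm of this function on $B_6$ is tight in $r$. Additive constants do not affect geodesics. By Proposition~\ref{gate}, the probability of a gate is bounded below along these scales. So the event $\mathcal G$ that gates occur at arbitrarily small dyadic scales has positive probability.

By locality, $\mathcal G$ is determined by $h|_{B_\rho}$ for every $\rho>0$. The Gaussian space generated by $h_{0,1}|_{B_\rho}$ is the closure of $C_c^\infty(B_\rho)$ in $H^{-d/2}(\R^d)$. These spaces have trivial intersection, because no non-zero distribution supported at a point belongs to $H^{-d/2}$. The intersection of the corresponding $\sigma$-algebras is therefore trivial, as one sees from the Wiener chaos expansion \cite{Jan}. Hence $\P(\mathcal G)=1$.

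A geodesic from $B_r$ to $\R^d\setminus B_{3r}$ contains one from $\partial B_r$ to $\partial B_{3r}$ inside $\overline{B_{3r}}$. This proves the first assertion of (a). For the second, take gates $p_1,p_2,\dots$ at strictly decreasing dyadic scales below $\rho/3$. Every geodesic from $0$ to $\R^d\setminus B_\rho$ visits all of them. By Theorem~\ref{strong}(b), all such geodesics agree between $p_k$ and $p_1$. Now let $k\to\infty$.

For (b), let $p$ be a gate at a scale $r$ so small that any two points of $\overline{B_{3r}}$ are joined by a geodesic. Splitting paths at $\partial B_{3r}$ gives
\[
D_h(x,y)=D_h(x,p)+D_h(p,y)\qquad\text{for }x\notin B_{3r},\ y\in B_r.
\]
So almost surely, for all $x_1,x_2\ne0$, the difference profile is constant near $0$. The same holds with any fixed point in place of $0$. By Fubini's theorem, it almost surely holds at Lebesgue-almost every point. The set on which a function is not locally constant is closed, and (b) follows.
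\end{proof}

\end{document}
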